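\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\R{{\bf R}}
\def\Q{{\bf Q}}
\def\P{{\bf P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{conj}[lemm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}

\begin{document}
\title{Pseudo-effective classes with vanishing pushforward}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Debarre, Jiang, and Voisin made three conjectures relating positive classes killed by a pushforward to contracted subvarieties. We show that a pseudo-effective $k$-dimensional class with zero pushforward is always supported, in homology, over a closed algebraic subset of dimension less than $k$. Their weak conjecture follows in codimension $2$, and in general from the standard conjectures. We prove their strong conjecture for all varieties of dimension at most $4$, and we disprove their conjecture on positive currents.
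\end{abstract}

\maketitle

\section{Introduction and results}

Let $\phi:X\to Y$ be a morphism of complex projective varieties. A subvariety of $X$ is {\em contracted} if its image has smaller dimension. A class in $H_{2k}(X,\R)$ is {\em pseudo-effective} if it is a limit of classes of effective real $k$-cycles. An effective cycle has zero pushforward exactly when its components are contracted, and Debarre, Jiang, and Voisin asked what remains of this in the limit.

\begin{conj}[{\cite[Conjectures 1.1 and 1.2]{djv}}]\label{conj1}
Let $\alpha\in H_{2k}(X,\R)$ be pseudo-effective, with $\phi_*\alpha=0$.

{\rm (Weak form)} The class $\alpha$ is a real linear combination of classes of contracted subvarieties.

{\rm (Strong form)} It is a limit of such combinations with nonnegative coefficients.
\end{conj}

On a smooth variety, they call {\em weakly pseudo-effective} any limit of cycle classes that are represented by closed positive currents.

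\begin{conj}[{\cite[Conjecture 1.3]{djv}}]\label{conj2}
For $X$ and $Y$ smooth, the Weak Conjecture \ref{conj1} extends to weakly pseudo-effective classes.
\end{conj}

The main theorem of \cite{djv} treats curves and divisors. The best later results known to us are those of Fulger and Lehmann, who work with numerical classes. They prove the Strong Conjecture for certain movable classes, and for fourfolds whose image has dimension at least $3$ (\cite{fl1}). They also prove the Weak Conjecture when $Y$ is smooth and every fiber has a Chow group of zero-cycles of rank $1$ (\cite{fl2}).

Our first result applies to all morphisms and to cycles of any dimension.

\begin{theo}\label{thweak}
Let $\alpha\in H_{2k}(X,\R)$ be pseudo-effective, with $\phi_*\alpha=0$.
\begin{itemize}
\item[(a)] There is a closed algebraic subset $T\subset Y$, with $\dim(T)<k$, such that $\alpha$ comes from $H_{2k}(\phi^{-1}(T),\R)$.
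\item[(b)] The Weak Conjecture \ref{conj1} holds if $k\ge\dim(X)-2$. It holds for all $k$ if the fibers of $\phi$ have dimension at most $2$.
\item[(c)] It holds in full generality if homological and numerical equivalence agree on smooth complex projective varieties.
\end{itemize}
\end{theo}

The assumption in (c) is one of Grothendieck's standard conjectures and follows from the Hodge conjecture. After the reductions of section \ref{sred}, the theorem is deduced in section \ref{sweak} from an inequality of Castelnuovo--Severi type with optimal exponent.

The next two results, proved in sections \ref{sfour} and \ref{scur}, settle all three conjectures in dimension $4$.

\begin{theo}\label{thstrong}
The Strong Conjecture \ref{conj1} holds whenever $\dim(X)\le4$.
\end{theo}

\begin{theo}\label{thfalse}
Conjecture \ref{conj2} is false. It fails for a morphism from a smooth fourfold to a smooth surface and the class of an integral algebraic cycle represented by a closed strongly positive current. This class is not pseudo-effective.
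\end{theo}

The last assertion also answers negatively the question, raised in \cite[\S1]{djv}, of whether weak pseudo-effectivity implies pseudo-effectivity. We do not prove the Strong Conjecture in dimension $5$ or more, and we do not remove the assumption in Theorem \ref{thweak}(c).

\section{Reduction to the smooth case}\label{sred}

Throughout, $H$ and $h$ are very ample classes on $X$ and $Y$. Pullbacks are often omitted from the notation, and $C$ denotes a positive constant that may change from line to line.

Every class $\beta\in H^{2k}(X,\R)$ is represented by a form on a neighborhood of $X$ in projective space. Hence $|\beta\cdot Z|\le C\,H^k\cdot Z$ for all effective $k$-cycles $Z$, and pseudo-effective classes of bounded degree form a compact set. In particular, for $\alpha$ pseudo-effective, $\phi_*\alpha=0$ is equivalent to $h^k\cdot\alpha=0$.

\begin{lemm}\label{bezout}
Let $f:X'\to X$ be a morphism of polarized projective varieties. There is a constant $C$ such that, for every subvariety $Z\subset X$, the degrees of the irreducible components of $f^{-1}(Z)$ add up to at most $C\deg(Z)$.
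\end{lemm}

\begin{proof}
Embed $X'$ in $\P^r$. Then $f^{-1}(Z)$ is the intersection of $\P^r\times Z$ with the graph of $f$. Apply the refined B\'ezout theorem (\cite[Example 12.3.1]{ful}) in the Segre embedding.
\end{proof}

The following is the homological form of a lifting property used in \cite{fl1}.

\begin{lemm}\label{lift}
There is a finite disjoint union $X'$ of smooth projective varieties of dimension at most $\dim(X)$, with a morphism $X'\to X$, such that every pseudo-effective class on $X$ is the image of a pseudo-effective class on $X'$.
\end{lemm}

\begin{proof}
Resolve $X$, then the components of the locus over which this resolution is not an isomorphism, and so on. By Lemma \ref{bezout}, each subvariety $Z\subset X$ is the birational image of a subvariety of $X'$ of degree at most $C\deg(Z)$. We conclude by compactness.
\end{proof}

Both forms of Conjecture \ref{conj1} for $X$ therefore follow from the same forms for $X'$.

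\section{The Weak Conjecture}\label{sweak}

Call $\beta\in H^{2k}(X,\R)$ {\em negligible} if $g^*\beta=0$ for every morphism $g:W\to X$ with $W$ smooth projective and $\dim\phi(g(W))<k$.

\begin{theo}\label{ineq}
If $\beta$ is negligible, there is a constant $C$ such that every effective $k$-cycle $Z$ on $X$ satisfies
$$(\beta\cdot Z)^2\le C\,(h^k\cdot Z)(H^k\cdot Z).$$
\end{theo}

For a K\"ahler class $\omega$, the {\em Hodge norm} $\|\beta\|_\omega$ is the smallest $L^2$-norm of a closed form representing $\beta$. It is attained by the harmonic form and depends only on the class $\omega$. Bounding such norms by degrees is a familiar device in complex dynamics (\cite{dinh}). We combine it with the following lemma, which is reminiscent of Schmid's estimate for monodromy-invariant classes (\cite{sch}).

\begin{lemm}\label{mono}
Let $V$ be a compact K\"ahler manifold and let $N=\sum c_jN_j$ be an effective divisor with smooth components. Assume that $\omega$ and $\omega+N$ are K\"ahler classes. If $\beta\in H^{2k}(V,\R)$ vanishes on each $N_j$, then $\|\beta\|_{\omega+N}\le\|\beta\|_\omega$.
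\end{lemm}

\begin{proof}
Join K\"ahler forms in the two classes by a segment $\omega_t=\omega+t\eta$. Fix $t$, represent $\beta$ by its harmonic form, and let $L$, $\Lambda$, $*$ be the usual operators for $\omega_t$. The variation of the harmonic form is exact, hence orthogonal to $\beta$, so only the variation of the metric contributes to the derivative of the norm. Diagonalizing $\eta$ at each point gives
$$\frac{d}{dt}\|\beta\|^2_{\omega_t}=\langle[\Lambda,\eta\wedge{}]\beta,\beta\rangle=\langle\eta\wedge\beta,L\beta\rangle-\int_V\eta\wedge\Lambda\beta\wedge*\beta .$$
The first term is zero, since $\eta\wedge\beta$ is exact and $L\beta$ is harmonic. As $\Lambda\beta$ and $*\beta$ are closed, the integral equals $\sum c_j\int_{N_j}\Lambda\beta\wedge*\beta$.

Let $\Lambda_j$ and $*_j$ be the operators on $N_j$, and set $\gamma=(\Lambda\beta)|_{N_j}$. At a point of $N_j$, let $\beta'$ be the tangential part of the contraction of $\beta$ with the unit normal bivector. Then $\gamma=\Lambda_j(\beta|_{N_j})+\beta'$ and $(*\beta)|_{N_j}=*_j\beta'$, so that
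$$(*\beta)|_{N_j}=*_j\bigl(\gamma-\Lambda_j(\beta|_{N_j})\bigr).$$
Harmonic projection commutes with $\Lambda_j$ and $*_j$, and it kills $\beta|_{N_j}$. The closed form $(*\beta)|_{N_j}$ thus has harmonic part $*_j\gamma_{\rm harm}$. Hence $\int_{N_j}\Lambda\beta\wedge*\beta=\|\gamma_{\rm harm}\|^2\ge0$, and the derivative is nonpositive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
By the Cauchy--Schwarz inequality, we may take $Z$ irreducible. We may assume that it is not contracted, since otherwise $\beta\cdot Z=0$. Negligibility is preserved by pullback. By resolution of singularities, Lemma \ref{bezout}, and induction on $\dim(X)$, it is enough to treat the case where $X$ is smooth and $Z$ is not contained in a proper closed subset of our choice. We also replace $Y$ by $\phi(X)$.

Let $U\subset Y$ be a smooth dense open subset over which $\phi$ is smooth, of relative dimension $e$. Resolve the closure of $X_U\times_UX_U$ in $X\times X$ by blow-ups over $Y\setminus U$. Call the result $\Xi$, with projections $p_1$ and $p_2$, and set $H_i=p_i^*H$. Let $\Theta\in H^{2e}(\Xi,\R)$ be the class of the closure of the diagonal.

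There are $m>0$ and an effective exceptional divisor $E$ such that $m(H_1+H_2)-E$ is ample. Choose an ample effective divisor $\Sigma\supset Y\setminus U$ such that $\Sigma-E$ is effective on $\Xi$. Then
$$A:=mH_2+(mH_1+\Sigma-E)$$
is ample. These choices do not depend on $Z$, and we assume $Z\not\subset\phi^{-1}(\Sigma)$.

Let $V$ be a resolution of the closure of $p_1^{-1}(Z\cap X_U)$. It has pure dimension $k+e$, and its components dominate $Z$. Represent $H_1$ by a hyperplane not containing $Z$. Then $mH_1+\Sigma-E$ pulls back to an effective divisor $N$ on $V$, whose components we may assume smooth. They lie over proper closed subsets of $Z$, so their images in $Y$ have dimension less than $k$. Thus $\beta_V:=p_2^*\beta$ vanishes on each of them.

The intersection of $V$ with the closure of the diagonal is represented by the diagonal copy of $Z$ plus a cycle lying over $\phi(Z)\cap\Sigma$. The class $\beta$ vanishes on the latter, so
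$$\beta\cdot Z=\int_V\beta_V\cup\Theta .$$

Let $\kappa$ be a K\"ahler class on $V$ and let $\delta>0$. Lemma \ref{mono} gives
$$|\beta\cdot Z|\le\|\beta_V\|_{A+\delta\kappa}\,\|\Theta\|_{A+\delta\kappa}\le\|\beta_V\|_{mH_2+\delta\kappa}\,\|\Theta\|_{A+\delta\kappa}.$$
Fix forms representing $\beta$ and $\Theta$, and K\"ahler forms representing $H$ and $A$, on $X$ and $\Xi$ respectively. Pullback by a map that does not increase lengths does not increase pointwise norms. Letting $\delta\to0$, we obtain
$$(\beta\cdot Z)^2\le C\,(H_2^{k+e}\cdot V)(A^{k+e}\cdot V).$$
Lemma \ref{bezout} for $p_1$ gives $A^{k+e}\cdot V\le C\,H^k\cdot Z$. The map $p_2$ sends $V$ onto a union of components of $\phi^{-1}(\phi(Z))$, with degree $\deg(Z/\phi(Z))$. So the same lemma for $\phi$ gives $H_2^{k+e}\cdot V\le C\,h^k\cdot Z$.
\end{proof}

\begin{rema}
The exponent cannot be improved. Let $E$ be an elliptic curve, $\phi:E\times E\to E$ the first projection, and $\beta=[\Delta]-[E\times0]-[0\times E]$. The graph $Z$ of multiplication by $n$ has $\beta\cdot Z=-2n$, while $h\cdot Z$ is constant and $H\cdot Z$ grows like $n^2$.
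\end{rema}

\begin{proof}[Proof of Theorem \ref{thweak}]
Passing to the limit in Theorem \ref{ineq}, we see that $\alpha$ is orthogonal to all negligible classes. By duality, it lies in a finite sum of spaces $g_*H_{2k}(W,\R)$ with $\dim\phi(g(W))<k$. This proves (a).

We turn to (b), where we may assume $\dim\phi(X)\ge k$. Surjective morphisms of smooth projective varieties are surjective on rational homology, so we may take for the $W$ resolutions of the components of $\phi^{-1}(T)$. Under either hypothesis, they have dimension at most $k+1$.

The image of their homology and the span of cycle classes are both defined over $\Q$. Hence $\alpha$ is a real combination of rational cycle classes lying in that image. The maps $g_*$ are morphisms of mixed Hodge structures and their sources are pure and polarizable, so these classes lift to Hodge classes on the $W$. The lifts have codimension at most $1$, and are algebraic by the Lefschetz $(1,1)$-theorem. This proves (b).

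For (c), we argue as Voisin does for classes supported on a subvariety (\cite{voi}). By Lemma \ref{lift}, we may assume $X$ smooth. If $\alpha$ is not in the span of contracted subvarieties, the assumption provides an algebraic class $\beta$ which vanishes on this span but not on $\alpha$. For every $g:W\to X$ with $\dim\phi(g(W))<k$, the class $g^*\beta$ is numerically trivial, hence zero. So $\beta$ is negligible, which is a contradiction.
\end{proof}

\section{The fourfold case}\label{sfour}

We prove Theorem \ref{thstrong} by contradiction. A counterexample yields a class $\beta$ that is positive on contracted surfaces and negative on a sequence of multisections. After base change, each multisection becomes a section $\sigma_0$ of large height. We construct sections of small height whose intersection with $\sigma_0$ is almost nonnegative, and whose average is close to $\beta$ over a general curve. The Hodge--Riemann relations then show that $\beta\cdot\sigma_0$ is almost nonnegative too.

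We write $N^1$ for the real N\'eron--Severi space. On a smooth projective fourfold, we use the following facts (\cite[\S\S1.6, 2.2, 11.4]{laz}), in which $a$ and $b$ are nef.
\begin{itemize}
\item {\em Siu's inequality:} $\vol(a-b)\ge a^4-4a^3b$. In particular, $a-\tau b$ is big when $0\le4\tau a^3b<a^4$ and $\tau\ge0$.
\item {\em Fujita approximation:} on a suitable modification, a big class is the sum of an effective class and of a nef class whose volume is as close as we wish to its own.
\item {\em The Hodge index theorem:} the form $q(x,y)=abxy$ on $N^1$ has at most one positive eigenvalue. Hence, if $q(\omega,\omega)>0$,
\begin{equation}\label{cs}
|q(x,y)|\le|x|_q|y|_q,\qquad\text{where}\quad|x|_q^2:=2\,\frac{q(x,\omega)^2}{q(\omega,\omega)}-q(x,x).
\end{equation}
\end{itemize}

\subsection{Reduction to a semistable family}

By Lemma \ref{lift} and \cite[Theorem 1.4]{djv}, the theorem holds in dimension at most $3$, and we may assume that $X$ is a smooth fourfold and $k=2$. Homological and numerical equivalence agree on $X$ (\cite{lie}). The cases $\dim\phi(X)\ge3$ are therefore covered by the results of \cite{fl1} recalled in the introduction. The cases $\dim\phi(X)\le1$ are trivial. We may thus assume that $\phi$ maps onto a surface $Y$.

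Suppose that the conjecture fails. The pseudo-effective classes orthogonal to $h^2$ form a face of the pseudo-effective cone, so it fails for an extremal class $\alpha$, which we take of degree $1$. Being extremal, $\alpha$ is the limit of classes $[Z_n]/(H^2\cdot Z_n)$ with $Z_n$ irreducible. By the result in dimension at most $3$, each proper closed subset of $X$ contains only finitely many $Z_n$. By separation, there is a rational algebraic class $\beta\in H^4(X,\R)$ which is nonnegative on contracted surfaces and negative on $\alpha$. In particular, $Z_n$ dominates $Y$ for large $n$.

We may replace $X\to Y$ by a morphism between generically finite covers. Indeed, by Lemma \ref{bezout}, the $Z_n$ lift to surfaces of comparable degree, which therefore have bounded degree over $Z_n$. We use this freedom three times.

First, $\beta$ is a polynomial in Chern classes of vector bundles, and these bundles acquire full flags on a modification. So we may assume that $\beta$ is a polynomial in divisor classes. Next, after Stein factorization and base change, we may assume that the geometric generic fiber is connected and that its N\'eron--Severi group is spanned by divisors on $X$.

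Finally, we apply semistable reduction, in the form that leaves the geometric generic fiber unchanged (\cite{alt,atw}, completing \cite{ak,karu}). It allows us to assume the following. The varieties $X$ and $Y$ are smooth, and $\phi$ is smooth over the complement of a simple normal crossing divisor $\Sigma$. The divisor $\phi^{-1}(\Sigma)$ has simple normal crossings. In local coordinates adapted to these divisors, $\phi$ is given by
$$y_1=\prod_{j\in J_1}x_j,\qquad y_2=\prod_{j\in J_2}x_j,$$
with $J_1$ and $J_2$ disjoint and nonempty. We call the components of $\phi^{-1}(\Sigma)$ {\em boundary divisors}.

We choose $H$ with $H-h$ ample. After adding a small multiple of $H^2$ to $\beta$ and rescaling, $\beta$ has degree $1$ on the fibers and, for some $\eps>0$,
\begin{gather}
\beta\cdot W\ge\eps H^2\cdot W\quad\text{for all contracted surfaces }W,\label{pos}\\
\beta\cdot Z_n\le-\eps H^2\cdot Z_n,\qquad h^2\cdot Z_n=o(H^2\cdot Z_n).\label{neg}
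\end{gather}

\begin{lemm}\label{nondeg}
We have $\liminf\,(hH\cdot Z_n)/(H^2\cdot Z_n)>0$.
\end{lemm}

\begin{proof}
Otherwise, along a subsequence on which the ratio tends to $0$, the currents $[Z_n]/(H^2\cdot Z_n)$ converge to a closed positive current $T$ with $\beta\cdot T<0$. For a $1$-form $\eta$ on $Y$ and a $3$-form $\gamma$ on $X$,
$$\Bigl|\int_{Z_n}\phi^*\eta\wedge\gamma\Bigr|^2\le C\,(hH\cdot Z_n)(H^2\cdot Z_n).$$
So $T\wedge\phi^*\eta=0$, and $(\chi\circ\phi)T$ is closed for every smooth function $\chi$ on $Y$.

Using finer and finer partitions of unity, we find closed positive currents $T'$ of mass $1$, with $\beta\cdot T'\le\beta\cdot T$, supported over sets of diameter tending to $0$. A limit of these is supported on one fiber. By the support theorem (\cite[III, \S2]{dem}), it is an effective combination of components of that fiber. This contradicts (\ref{pos}).
\end{proof}

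We will use the logarithmic diagonal, as in \cite{ks}. Blow up in $X\times X$ the product of the ideals of the $D\times D$, for $D$ a boundary divisor. In this section, $\Xi$ denotes the strict transform of $X\times_YX$, and $\Delta\simeq X$ that of the diagonal. Near $\Delta$, the ratios $x'_j/x_j$ of boundary coordinates are units, and $\Xi$ is given by two equations of the form $\prod_{j\in J_i}(x'_j/x_j)=1$ or $x_j'=x_j$. Thus {\em both projections $\Xi\to X$ are smooth along $\Delta$}. In particular, the Thom class of $\Delta$ defines a class $\Theta\in H^4(\Xi,\R)$. We fix an ample class $A$ on $\Xi$ equal to a multiple of $H_1+H_2$ minus an exceptional divisor.

Let $\widehat\Xi$ be obtained by resolving the singularities of $\Xi$ and blowing up $\Delta$, and let $G$ be the exceptional divisor over $\Delta$. On $\widehat\Xi$, we have
\begin{equation}\label{theta}
\Theta=G\cdot(c-G),
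\end{equation}
where $c$ is the pullback from $X\simeq\Delta$ of the first Chern class of the normal bundle of $\Delta$.

\subsection{Small classes}

A {\em model} consists, for each $n$, of a smooth projective surface $B$ with a surjective morphism $\sigma_0:B\to Z_n$, and of a smooth projective modification $V$ of $X\times_YB$. All objects on a model depend on $n$, which we omit from the notation. Limits and the symbols $o$ and $O$ refer to a fixed nonprincipal ultrafilter on the indices $n$. (Taking limits of heights in this way is inspired by the globally valued fields of Ben Yaacov and Hrushovski.)

Let $F$ be the class of a general fiber of $V\to B$, and set
$$P:=\sigma_0^*H\in N^1(B),\qquad d:=h\cdot P .$$
On $V$, the class $H$ is pulled back from $X$, and $P$ from $B$. Since $\phi_*(H^3)$ is a divisor class on $Y$, we have $H^3x\le C\,(h\cdot x)$ for every nef class $x$ on $B$. Together with (\ref{neg}) and Lemma \ref{nondeg}, this gives
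$$hP=dF,\quad P^2=O(d)F,\quad P^3=0,\quad H^3P\asymp d,\quad H^4=o(d).$$
We {\em enlarge} a model by replacing $B$ with a generically finite cover and $V$ with a variety dominating it. This multiplies $d$ and all intersection numbers by the same factor. Rational maps will be made into morphisms in this way without further comment.

A nef class $M\in N^1(V)$ is {\em moderate} if $(H+P)^3M=O(d)$. It is {\em small} if $H^3M=o(d)$ and $H^2PM=O(d)$. A {\em section} is a $Y$-morphism $\sigma:B\to X$, and it is {\em small} if $\sigma^*H$ is. For a class $x$ on a modification of $X\times_YX$, we denote by $x_\sigma$ its pullback to $V$ by $(\sigma,{\rm id})$.

\begin{lemm}\label{small}
{\rm (a)} Small classes are moderate. A product of four moderate classes is $O(d)$, and a product of four small classes is $o(d)$.

{\rm (b)} Let $x$ be an ample class on $\widehat\Xi$, or on a fixed blow-up of $X\times_YX$ whose center does not dominate $Y$. Then $x_{\sigma_0}$ is moderate. If $\sigma$ is small, then $x_\sigma$ is small and $(H+P)^3x_\sigma\le C(d+\sigma^*H\cdot P)$.
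\end{lemm}

\begin{proof}
For $M$ nef, $HP^2M\le C\,HhPM\le C\,H^2PM$. So small classes are moderate. Given four small classes $M_i$, let $\delta\to0$ so slowly that $H^4$ and the $H^3M_i$ are $o(\delta d)$, and set $\omega=H+\delta P$. Then $\omega^4\asymp\delta d$ and $\omega^3M_i=O(\delta d)$. By Siu's inequality, $C\omega-M_i$ is big, so $M_1M_2M_3M_4=O(\delta d)$. The same argument with $\delta=1$ treats moderate classes.

For (b), note that for $m$ large, $m(H_1+H_2)-x$ is represented by an effective divisor not containing the image of $V$. Hence $m(\sigma^*H+H)-x_\sigma$ is effective.
\end{proof}

\subsection{Sections with prescribed heights}

For $x\in N^1(V)$ and a section $\sigma$ lifted to $V$, possibly on a larger model, we write
$$x(\sigma):=\sigma^*x\cdot P,\qquad x(\beta):=\beta\cdot x\cdot P .$$

\begin{prop}\label{sections}
There is a model with the following property. Given finitely many small classes $x$ on any larger model, there is, on a still larger model, a small section $\sigma$ such that $(\sigma_0,\sigma):B\to\Xi$ is a morphism and
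\begin{itemize}
\item[(i)] $x(\sigma)=x(\beta)+o(d)$ for each of the given classes;
\item[(ii)] $\deg(\sigma_0,\sigma)^*\Theta\ge-o(d)$.
\end{itemize}
\end{prop}

\begin{proof}
We maximize a volume under a linear constraint, following the approach to movable curves in \cite{bdpp,bfj,lx}. For $\gamma\in H^6(V,\R)$, set $\langle\gamma\rangle=\lim\gamma P/d$. The intersection of an effective divisor of $V$ with a general member of $|P|$ lies over a curve of $Y$. So (\ref{pos}) gives
\begin{equation}\label{mov}
\beta Px\ge\eps H^2Px\qquad\text{for every pseudo-effective }x\in N^1(V).
\end{equation}

Let $v$ be the supremum of $\langle M^3\rangle$ over all models and all small classes $M$ with $\langle\beta M\rangle\le1$. It is positive, because $H$ is small. It is finite by (\ref{mov}) and the Khovanskii--Teissier inequality $(M^3P)(H^3P)^2\le(H^2PM)^3$.

The supremum is attained. Indeed, take a maximizing sequence $M^{(j)}$, and use at the index $n$ the model and the class numbered $j(n)$. If $j(n)\to\infty$ slowly enough, the resulting class $M$ satisfies $H^3M=o(d)$, $\langle\beta M\rangle\le1$, and $\langle M^3\rangle=v$. It is small by (\ref{mov}). By homogeneity, $\langle\beta M\rangle=1$. After a negligible perturbation, we may assume that $M$ is ample and rational. We show that the model carrying $M$ has the required property.

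\medskip\noindent{\bf Claim.} If $x=x_1-x_2$ is a difference of small classes on a larger model, then $\langle M^2x\rangle=v\langle\beta x\rangle$.

\medskip
Fix a small real number $s>0$, and set $M_1=M+sx_1$ and
$$w:=\langle M_1^3\rangle-3s\langle M_1^2x_2\rangle=v+3s\langle M^2x\rangle+O(s^2)>0 .$$
Let $\delta\to0$ so slowly that all products of four classes among $H,M,x_1,x_2$ are $o(\delta d)$. Siu's inequality gives
$$\vol(M_1+\delta P-sx_2)\ge4\delta d\,(w+o(1)).$$
Let $M'$ be a nef Fujita approximation of this class, with $M'^4\ge4\delta d\,(w+o(1))$. We have $H^3M'\le(1+o(1))\delta H^3P$ and $H^2PM'=O(d)$, so $M'$ is small. By (\ref{mov}), $\langle\beta M'\rangle\le1+s\langle\beta x\rangle$.

By Siu's inequality again, $M'-\tau P$ is pseudo-effective for $\tau=M'^4/(4M'^3P)$. Intersecting with $H^3$ gives $\tau\le(1+o(1))\delta$, hence $\langle M'^3\rangle\ge w$. The definition of $v$ now yields
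$$v+3s\langle M^2x\rangle+O(s^2)\le v\,(1+s\langle\beta x\rangle)^3 .$$
Letting $s\to0$, and then replacing $x$ with $-x$, proves the claim.

\medskip
Taking $x=h$ in the claim gives $\lim M^2F=v$. Now work on a model that carries the given classes and on which $(\sigma_0,{\rm id}):V\to\widehat\Xi$ is a morphism. There, $M$ is semiample and big. Let $T\subset V$ be the intersection of two general members of a base-point-free multiple $|mM|$. It is a smooth irreducible surface, of degree $m^2(v+o(1))$ over $B$.

We take $T$ as the new base and the projection $T\to X$ as $\sigma$. This section is small, because $M^2Hh=o(d)$ and $M^2HP=O(d)$. Property (i) follows from the claim.

It remains to prove (ii). The class $c-G$ is ample on the fibers of $G\to\Delta\simeq X$, so $c-G+CH$ is ample on $G$. Since $T$ is not contained in $G$, formula (\ref{theta}) gives $\Theta\cdot T\ge-C\,HG\cdot T$. It is thus enough to prove $HM^2G=o(d)$ on $V$. Note that $G$ is a difference of moderate classes.

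Set $\omega=H+\delta P$, with $\delta\to0$ slowly as above, and apply (\ref{cs}) to the forms $q$ defined by $H^2$ and by $H(H+M)$. For both, $q(\omega,\omega)\asymp\delta d$ and $|M|_q^2=O(\delta d)$. The divisor $G$ of $V$ maps to a surface in $X\times X$, so $H^2\omega G=0$. For the first form, this gives $|G|_q^2=O(d)$, hence $H^2MG=O(\delta^{1/2}d)$. For the second form, it follows that
$$q(G,\omega)=H^2MG+\delta HMPG=O(\delta^{1/2}d).$$
So again $|G|_q^2=O(d)$, and $H(H+M)MG=O(\delta^{1/2}d)$. Subtracting the two estimates proves (ii).
\end{proof}

\subsection{Averaging over a general curve}

From now on, $N$ is a positive integer, which stays fixed when we take limits in $n$. The constants in $C$ and $O$ are independent of $N$, and $C_N$ denotes a constant that may depend on it.

\begin{prop}\label{average}
On some model, there are small sections $\sigma_1,\dots,\sigma_N$, satisfying {\rm (ii)} above and $H(\sigma_i)=H(\beta)+o(d)$, with the following property. Set
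$$u:=\frac1N\sum_{i=1}^N\Theta_{\sigma_i}-\beta,\qquad\theta:=H+\frac1N\sum_{i=1}^NA_{\sigma_i}.$$
Then every $x\in N^1(V)$ with $xHF=0$ satisfies
$$(uPx)^2\le\frac{Cd}{N}\,(-x^2\theta P).$$
\end{prop}

\begin{proof}
On any model, let $\Gamma\subset B$ be a very general member of $|P|$, and set $X_\Gamma=X\times_Y\Gamma$. Sections restrict to sections of $X_\Gamma\to\Gamma$. For two such sections $p,p'$ and a divisor class $K$ on a blow-up of $X\times_YX$ as in Lemma \ref{small}(b), we write $K(p,p')=\deg(p,p')^*K$.

We attach to $p$ two vectors $a(p)$ and $b(p)$. They measure the difference between $p$ and $\beta$ in the Albanese variety and in the singular fibers.

\medskip\noindent{\bf Step 1: the Albanese vector.}
Let $a(p)$ be the Albanese class, with rational coefficients, of the zero-cycle $p-\beta$ on the generic fiber. The class $H$ defines a polarization of the Picard variety. We use the N\'eron--Tate pairing $(\ ,\ )$ over $\Gamma$ for the dual polarization of the Albanese variety.

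Let $L$ be a symmetric divisor defining a multiple of that polarization, extended to a projective model over $Y$. On a blow-up, $[2]^*L-4L$ is equivalent to a vertical divisor, so its degree on every section over $\Gamma$ is $O(d)$. By Tate's telescoping argument, the canonical height differs from the height attached to $4^{-r}[2^r]^*L$ by $O(4^{-r}d)$. Thus, for each $\eta>0$, there is a divisor class $\Pi$ on a fixed blow-up of $X\times_YX$, with center not dominating $Y$, such that
$$|\Pi(p,p')-(a(p),a(p'))|\le\eta d .$$
This also holds for multisections, with normalized degrees.

Taking $\eta=1$, we see that $\|a(p)\|^2=O(d)$ when $H(p)=O(d)$. We now fix $\Pi$ for $\eta=1/N$. The class $\beta$ is a fixed combination of complete intersections of very ample divisors. Choosing these divisors general represents $\beta$ by a combination of multisections of bounded total degree, on which $a$ sums to zero. Hence $\Pi_p(\beta)=O(d/N)$, and
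\begin{equation}\label{aa}
(a(p),a(p'))=\Pi_p(p')-\Pi_p(\beta)+O(d/N).
\end{equation}

\medskip\noindent{\bf Step 2: the vertical vector.}
Let $y\in\Gamma$ lie over $\Sigma$. Let $\ell_1\ge\ell_2$ be the orders at $y$ of the equations of the branches of $\Sigma$, with $\ell_2=0$ if there is only one branch. We have $\sum_y(\ell_1+\ell_2)=O(d)$.

A {\em block} $Q$ is a connected component of $X_y\cap D$ or of $X_y\cap D\cap D'$, where $D$ and $D'$ are boundary divisors over different branches. Blocks are labeled by the divisors that define them. Each is a union of components of $X_y$, and their number is bounded. The {\em weight} $\ell_Q$ is $\ell_i$ in the first case, if $D$ lies over the $i$th branch, and $\ell_2$ in the second.

If $p(y)\notin Q$, set $m_Q(p)=0$. Otherwise, let $m_Q(p)$ be $\ord_yp^*D$ in the first case, and $\min(\ord_yp^*D,\ord_yp^*D')$ in the second. Let $s_y(p)$ be the sum of the numbers $\min(\ord_yp^*D,\ord_yp^*D'')$ over all pairs of distinct boundary divisors $D,D''$ over the same branch. Define
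\begin{gather*}
K(p,p')=\sum_{y,Q}\min(m_Q(p),m_Q(p')),\\
K'(p)=\sum_{y,Q}(\beta\cdot Q)\,m_Q(p),\qquad\Omega(p)=\sum_ys_y(p).
\end{gather*}

These are the degrees of fixed divisor classes on blow-ups of $X\times_YX$ or $X$ with centers over $\Sigma$. For $\Omega$, blow up the $D\cap D''$. The strata $D$ and $D\cap D'$ are flat with reduced fibers over their images, so their Stein factorizations are \'etale. The pairs of points lying in the same connected component of a fiber therefore form an open and closed subscheme of the fibered square of each stratum. Blowing up these subschemes gives $K$. Finally, $\beta\cdot Q$ is constant on each connected component of a stratum, which gives $K'$.

For each branch, choose among the $x_j$, $j\in J_i$, one of maximal order along $p$. The vanishing of the chosen coordinates defines a component $E_y(p)$ of $X_y$ through $p(y)$. Let $\chi_Q(p)$ be $1$ if $E_y(p)\subset Q$, and $0$ otherwise. The orders of the boundary coordinates that were not chosen add up to at most $s_y(p)$, so
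$$|m_Q(p)-\ell_Q\chi_Q(p)|\le s_y(p).$$
Set $b(p)=(\chi_Q(p)-\beta\cdot Q)_{y,Q}$, with the scalar product $(b,b')=\sum\ell_Qb_Qb'_Q$. Then $\|b(p)\|^2=O(d)$.

The degree of $\beta$ on a vertical divisor of a modification of $X_\Gamma$ depends only on the pushforward of that divisor to $X_\Gamma$. This gives $\Omega(\beta)=0$, $K_p(\beta)=K'(p)$, and $K'(\beta)=\sum\ell_Q(\beta\cdot Q)^2$. Expanding the scalar product, we obtain
\begin{equation}\label{bb}
(b(p),b(p'))=(K_p-K')(p')-(K_p-K')(\beta)+O(\Omega(p)+\Omega(p')).
\end{equation}

\medskip\noindent{\bf Step 3: choice of the sections.}
Let $L_1,\dots,L_\rho$ be divisor classes on $X$ that restrict to a basis of $H^\perp$ in the N\'eron--Severi space of the geometric generic fiber. Choose $\sigma_1,\dots,\sigma_N$ successively by Proposition \ref{sections}. For $\sigma_j$, impose (i) for the classes
$$H,\ L_1,\dots,L_\rho,\ \Omega,\ K',\qquad\text{and}\qquad K_{\sigma_i},\ \Pi_{\sigma_i}\quad(1\le i<j),$$
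all of which are differences of small classes. Then $\Omega(\sigma_j)=o(d)$. By (\ref{aa}) and (\ref{bb}), the scalar products of the vectors of $\sigma_i$ and $\sigma_j$, for $i\ne j$, are $O(d/N)$. The averages $\bar a$ and $\bar b$ of the $a(\sigma_i)$ and of the $b(\sigma_i)$ therefore satisfy
\begin{equation}\label{avg}
\|\bar a\|^2+\|\bar b\|^2=O(d/N).
\end{equation}

\medskip\noindent{\bf Step 4: decomposition of $x$.}
Let $R_i$ be the normalization of the graph of $(\sigma_i,{\rm id}):X_\Gamma\dashrightarrow\Xi$. Let $R$ be a common resolution of the $R_i$, with the same generic fiber, whose fibers have simple normal crossing supports.

On $R$, or on any smooth modification of it, consider classes $x$ with $xHF=0$, and set $e(x)=-x^2\theta$. On the generic fiber, the nef classes $H-h$ and $A_{\sigma_i}$ are proportional to $H$. By the Hodge index theorem, $-x^2(H-h)$ and $-x^2A_{\sigma_i}$ are nonnegative. Hence
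\begin{equation}\label{energy}
e(x)\ge-x^2h=-d\,x^2F\ge0 .
\end{equation}

Given $x$ as in the proposition, restrict it over $\Gamma$, pull it back to a variety dominating $R$, and push it forward to $R$. This changes neither $u\cdot x$ nor $xHF$. It does not increase $e(x)$, because the discarded part is $e$-orthogonal to $N^1(R)$. We must thus prove, for $x\in N^1(R)$ with $xHF=0$, that
\begin{equation}\label{goal}
(u\cdot x)^2\le\frac{Cd}N\,e(x).
\end{equation}

We use two facts from N\'eron's theory (\cite{ner,kun}). A divisor class that is numerically trivial on the generic fiber is the sum of a vertical class and of a class $z$ that is numerically trivial on every fiber. The degree of such a $z$ on a $1$-cycle of relative degree $0$ is, up to sign, the N\'eron--Tate pairing of $z$ with the Albanese class of the cycle.

Since the image of $\Gamma$ passes through a very general point of $Y$, we can write
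$$x=\sum c_jL_j+z+f,$$
with $z$ as above and $f$ vertical. By (\ref{energy}), $d\sum c_j^2\le Ce(x)$, and $e(L_j)=O(d)$ by Lemma \ref{small}. As $z$ and $f$ are $e$-orthogonal, it follows that $e(z)+e(f)\le Ce(x)$. We may therefore treat the three terms separately.

The first term satisfies the required bound because $u\cdot L_j=o(d)$. For the second, the Albanese class of $z\theta$ is a fixed multiple of the image of $z$ by the polarization. So $e(z)$ is a fixed multiple of the N\'eron--Tate height of $z$. The Cauchy--Schwarz inequality gives $(u\cdot z)^2\le C\|\bar a\|^2e(z)$, and we conclude by (\ref{avg}).

\medskip\noindent{\bf Step 5: the vertical term.}
Write the fiber of $R$ over $y$ as $\sum m_EE$, and the part of $f$ over $y$ as $f_y=\sum f(E)m_EE$. If $y$ does not lie over $\Sigma$, then $u\cdot f_y=0$. For any divisor class $L$,
$$-f_y^2L=\sum_{\{E,E'\}}m_Em_{E'}\,(f(E)-f(E'))^2\,(L\cdot E\cdot E').$$

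Suppose that $L$ comes from a relatively ample line bundle on a normal model dominated by $R$. Let $E$ and $E'$ be components of a fiber of that model. Assume that they meet along a curve at whose general point the model has equation $x_1x_2=\tau^r$, where $\tau$ is a parameter on $\Gamma$. Then
\begin{equation}\label{res}
(f(E)-f(E'))^2\le r\,(-f_y^2L).
\end{equation}
Indeed, over a general transversal slice, the fiber of $R$ contains a chain joining $E$ to $E'$ whose multiplicities satisfy $\sum1/(m_jm_{j+1})=r$. The degree of $L$ on a double curve of $R$ is at least the number of nodes of the chain that it contains. So (\ref{res}) follows from the Cauchy--Schwarz inequality.

Apply (\ref{res}) first to $X_\Gamma$ and $H$, where $r$ is $\ell_1$ or $\ell_2$. Consider, on the set of components of $X_y$, the measure
$$\mu_y=\frac1N\sum_i[E_y(\sigma_i)]-\sum_E(\beta\cdot E)[E].$$
It has total mass $0$, and $\mu_y(Q)=\bar b_Q$ for each block. The blocks defined by a single divisor over the first branch partition the components. On each of them, the squared oscillation of $f$ is at most $C\ell_2(-f_y^2H)$. On all of $X_y$, it is at most $C\ell_1(-f_y^2H)$. When $\ell_2>0$, each component is itself a block of weight $\ell_2$. Therefore
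\begin{equation}\label{v1}
\Bigl(\sum_E\mu_y(E)f(E)\Bigr)^2\le C\Bigl(\sum_Q\ell_Q\bar b_Q^2\Bigr)(-f_y^2H).
\end{equation}

Next, apply (\ref{res}) to $R_i$ and $A_{\sigma_i}$. The section $\sigma_i$ lies in the smooth locus of $R_i\to\Gamma$, and $\Theta_{\sigma_i}$ is its class there. So $\Theta_{\sigma_i}\cdot f_y=f(E_y^i)$, where $E_y^i$ is the component of the fiber of $R_i$ that it meets.

Near $\sigma_i(y)$, the variety $X_\Gamma$ is toric up to a smooth factor. It corresponds to the polytope defined by $\xi_j\ge0$ and $\sum_{j\in J_l}\xi_j=\ell_l$, with one equation for each branch. The model $R_i$ corresponds to the subdivision by the hyperplanes $\xi_j=\ord_y\sigma_i^*x_j$, and $E_y^i$ to their common point.

Starting from this point, lower to $0$ one at a time the coordinates not chosen in Step 2, raising the chosen ones accordingly. This path follows edges of the subdivision, ends at the vertex $E_y(\sigma_i)$, and has lattice length at most $s_y(\sigma_i)$. It has a bounded number of edges, and an edge of lattice length $r$ gives an equation $x_1x_2=\tau^r$. Thus
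\begin{equation}\label{v2}
\bigl(f(E_y^i)-f(E_y(\sigma_i))\bigr)^2\le C\,s_y(\sigma_i)\,(-f_y^2A_{\sigma_i}).
\end{equation}
Combining (\ref{v1}) and (\ref{v2}) over all $y$ and $i$ by the Cauchy--Schwarz inequality, we get
$$(u\cdot f)^2\le C\Bigl(\|\bar b\|^2+\frac1N\sum_i\Omega(\sigma_i)\Bigr)e(f)\le\frac{Cd}N\,e(f).$$
This proves (\ref{goal}).
\end{proof}

\subsection{End of the proof of Theorem \ref{thstrong}}

Set $\Theta_0=\Theta_{\sigma_0}$. For $i\ge1$, the pullback of $\Xi\to X$ by $\sigma_i$ is smooth near its tautological section. There, the ideals $(\sigma_0^*x_j,x_j)$ equal $(\sigma_0^*x_j,\sigma_i^*x_j)$, and these are invertible because $(\sigma_0,\sigma_i):B\to\Xi$ is a morphism. So $(\sigma_0,{\rm id})$ is a morphism to $\Xi$ near that section, and
$$\Theta_{\sigma_i}\cdot\Theta_0=\deg(\sigma_0,\sigma_i)^*\Theta\ge-o(d).$$
On the other hand, $\beta\cdot\Theta_0=\deg\sigma_0^*\beta\le-\eps d$ by (\ref{neg}). Hence $u\cdot\Theta_0\ge\eps d-o(d)$. For $N$ large, this contradicts the following proposition, which therefore completes the proof.

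\begin{prop}
We have $|u\cdot\Theta_0|\le CN^{-1/2}d$.
\end{prop}

\begin{proof}
Fix $t\in(0,1]$, independent of $n$. The constants $C$ and $C_N$ below do not depend on $t$. Choose an ample class $\widehat A$ on $\widehat\Xi$, represented by a K\"ahler form that dominates fixed semipositive forms representing $A$, $H_1$, and $H_2$. Choose an ample class $\kappa$ on $V$ with $(H+P)^3\kappa=o(d)$. Set
$$\widehat A_0=\widehat A_{\sigma_0},\qquad\omega_0=H+\frac1N\sum_{i=1}^N\widehat A_{\sigma_i}+\kappa,\qquad\omega=\omega_0+t\widehat A_0 .$$
The class $\omega_0$ is small, and $\omega$ is moderate uniformly in $N$ and $t$. We have $\omega^4\asymp td$ and, as forms, $\omega\ge\theta$ and $\omega\ge tP$. We use the Hodge norm $\|\ \|$ of $\omega$, and we take $\omega$ as the reference class in (\ref{cs}).

We need three elementary estimates. First, on $N^1(V)$ the Hodge norm is equivalent to $|\ |_q$ for $q=\omega^2$. So $\|x\|^2=O(d/t)$ when $x$ is moderate.

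Second, let $a\le\lambda\omega$ and $b\le\lambda'\omega$ be closed semipositive forms, and let $q=ab$. Using the harmonic representative of $x$, we get
\begin{equation}\label{comp}
|x|_q^2\le C\int_V|x|^2\,a\wedge b\wedge\omega^2\le C\lambda\lambda'\|x\|^2 .
\end{equation}

Third, every algebraic class $w\in H^4(V,\R)$ satisfies
\begin{equation}\label{hr}
\|w\|^2\le C\bigl(|w^2|+\nu(w)^2\bigr),\qquad\text{where}\quad\nu(w):=\sup_{0\ne x\in N^1(V)}\frac{|w\omega x|}{\|x\|}.
\end{equation}
Indeed, write $w=w_0+\omega x_0$, with $w_0$ primitive and $x_0\in N^1(V)$. Then $\|\omega x_0\|\asymp\|x_0\|\asymp\nu(w)$, and the Hodge--Riemann relations give $\|w_0\|^2=w_0^2=w^2-\omega^2x_0^2$.

\medskip\noindent{\bf The norm of $\Theta_0$.}
By (\ref{theta}), $\Theta_0$ is a fixed combination of products $ab$ of pullbacks by $(\sigma_0,{\rm id})$ of ample classes on $\widehat\Xi$. In particular, $\Theta_0^2=O(d)$. For $q=a\omega$, we have $q(\omega,\omega)\ge PH^3/C$, so $|b|_q^2=O(d)$. By (\ref{comp}), $|x|_q^2\le C\|x\|^2/t$. Thus $\nu(ab)^2\le Cd/t$, and (\ref{hr}) gives
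\begin{equation}\label{n0}
\|\Theta_0\|^2\le Cd/t .
\end{equation}

\medskip\noindent{\bf The norm of $u$.}
The class $u$ is a combination of products $ab$, where $a$ and $b$ are pullbacks of fixed ample classes from $X$, or from $\widehat\Xi$ by some $(\sigma_i,{\rm id})$ with $i\ge1$. Call these classes, together with $H$ and $\omega_0$, {\em basic}. They are small, so $u^2=o(d)$. They are represented by forms lying between $H/C$ and $C_N\omega$. For $q=ab$ with $a$ and $b$ basic, we thus have
$$q(\omega,\omega)\ge td/C,\qquad|x|_q\le C_N\|x\| .$$

Let $a'$ be a third basic class. Choose the bounded number $\mu$ such that $w=a'-\mu H$ satisfies $q(w,\widehat A_0)=0$. Then $q(w,\omega)$ and $q(w,w)$ are $o(d)$, so $|w|_q^2=o(d)$. Hence $aba'x=\mu\,abHx+o(d^{1/2})\|x\|$. Repeating this for the two other factors, we find that every fixed cubic polynomial $\gamma$ in basic classes satisfies
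\begin{equation}\label{cubic}
\gamma x=\frac{\gamma P}{H^3P}\,H^3x+o(d^{1/2})\|x\| .
\end{equation}
Here the coefficient is identified by taking $x=P$. We have also used the bound $|H^3x|\le C(td)^{1/2}\|x\|$, which follows from $H\le\omega$.

Set $\lambda=H^3\widehat A_0/H^3P=O(1)$ and $\zeta=\widehat A_0-\lambda P$, so that $H^3\zeta=0$. We estimate the three terms of
$$u\omega x=t\lambda\,uPx+u\omega_0x+t\,u\zeta x .$$

For the first term, write $x=x'+c'H$ with $x'HF=0$. Since $d\,xHF=xHhP$ and $P\omega^3=O(d)$, the harmonic representative of $x$ gives
$$c'^2d+|x'^2\theta P|\le C\int_V|x|^2\,P\wedge\omega^3\le C\|x\|^2/t .$$
Proposition \ref{average} and the relation $uPH=o(d)$ then give
$$|t\lambda\,uPx|\le CN^{-1/2}(td)^{1/2}\|x\| .$$

For the second term, apply Proposition \ref{average} to $\omega_0$ minus a bounded multiple of $H$. This gives $|u\omega_0P|\le CN^{-1/2}d$. By (\ref{cubic}),
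$$|u\omega_0x|\le CN^{-1/2}(td)^{1/2}\|x\| .$$

For the third term, let $q=ab$ with $a$ and $b$ basic. By (\ref{cubic}), $q(\zeta,\omega_0)=o(d)$. Hence $q(\zeta,\omega)=O(td)$, and $|\zeta|_q^2=O(d)$. So $|t\,u\zeta x|\le C_N\,t\,d^{1/2}\|x\|$.

By (\ref{hr}), these estimates give
$$\|u\|\le\bigl(CN^{-1/2}+C_Nt^{1/2}\bigr)(td)^{1/2}.$$
Choose $t$ with $C_Nt^{1/2}\le N^{-1/2}$. With (\ref{n0}), we obtain $|u\cdot\Theta_0|\le\|u\|\,\|\Theta_0\|\le CN^{-1/2}d$.
\end{proof}

\section{Weakly pseudo-effective classes}\label{scur}

We construct the example announced in Theorem \ref{thfalse}. Let $E=\C/\Z[i]$. Let $S$ be the blow-up of $E^2$ at the base points of a Lefschetz pencil, and let $t:S\to\P^1$ be the resulting fibration. Denote by $z_1,z_2$ the coordinates on this copy of $E^2$, and by $w_1,w_2$ those on a second copy. Set
$$X=S\times E^2,\qquad Y=\P^1\times E,\qquad\phi=(t,w_1),$$
and consider the closed real $(2,2)$-form
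$$\gamma=2\,{\rm Re}\,(dz_1\wedge dz_2\wedge d\overline w_1\wedge d\overline w_2).$$
The real and imaginary parts of $dz_j\wedge d\overline w_j$ are integral $(1,1)$-classes, so $[\gamma]$ is the class of an integral algebraic cycle. We also have $\gamma^2>0$.

\begin{lemm}\label{van}
The class $[\gamma]$ has degree $0$ on every contracted surface.
\end{lemm}

\begin{proof}
Let $\Gamma$ be the normalization of a curve in $Y$. If $\Gamma\to\P^1$ is constant, the form $dz_1\wedge dz_2$ vanishes on $X\times_Y\Gamma$. Otherwise, $X\times_Y\Gamma$ is resolved by $S'\times E$, where $S'$ is a resolution of $S\times_{\P^1}\Gamma$. It is enough to show that the $(2,1)$-form $dz_1\wedge dz_2\wedge d\overline w_1$ is exact on $S'$. By duality, this means that
\begin{equation}\label{int}
\int_{S'}dz_1\wedge dz_2\wedge d\overline w_1\wedge\overline\eta=0
\end{equation}
for every holomorphic $1$-form $\eta$ on $S'$.

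The class of $\eta$ on a general fiber of $S'\to\Gamma$ is fixed by a subgroup of finite index of the monodromy group of the pencil. By the Picard--Lefschetz formula, it is orthogonal to all vanishing cycles, so it comes from $E^2$. Thus $\eta$ is the sum of a holomorphic form from $E^2$ and of one from $\Gamma$.

For a form from $\Gamma$, the integrand in (\ref{int}) is zero. For a form from $E^2$, the projection formula replaces $dw_1$ by its trace on $S$. This trace is the pullback of a holomorphic $1$-form on $\P^1$, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thfalse}]
Choose a probability measure $\mu$ on $\P^1$ whose density is smooth and positive away from the critical values of $t$, and comparable to $|t-c|^{-1}$ near each critical value $c$. The form $t^*\mu$ has integrable coefficients and is an average of currents of integration on fibers. So
$$\vartheta:=t^*\mu+\tfrac i2\,dw_1\wedge d\overline w_1$$
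is a closed positive current, whose class is the pullback of a divisor class on $Y$.

Fix a K\"ahler metric on $S$ and an integral K\"ahler form $\omega$ on $X$. Away from the singular fibers, let $a$ be a unit covector proportional to $dt$. Near a critical point, $t-c=x_1x_2$ in suitable coordinates, and $|dt|^2/|t-c|$ is comparable to $(|x_1|^2+|x_2|^2)/|x_1x_2|\ge2$. Hence $ia\wedge\overline a\le C\,t^*\mu$ almost everywhere on $S$.

Write $dz_1\wedge dz_2=a\wedge b$, with $b$ bounded. Then
$$\gamma=-2\,{\rm Re}\bigl((a\wedge d\overline w_1)\wedge(b\wedge d\overline w_2)\bigr)$$
is a sum of two products $\xi\wedge\zeta$ of real $(1,1)$-forms with $\pm\xi\le C\vartheta$ and $\pm\zeta\le C\omega$. The identity
$$2(C^2\vartheta\wedge\omega+\xi\wedge\zeta)=(C\vartheta+\xi)\wedge(C\omega+\zeta)+(C\vartheta-\xi)\wedge(C\omega-\zeta)$$
shows that the closed current $\gamma+m\,\vartheta\wedge\omega$ is strongly positive for every large integer $m$.

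Its class $\alpha$ is that of an integral algebraic cycle. We have $\phi_*\alpha=0$, since $\gamma$ and $\vartheta$ vanish on a general fiber of $\phi$. The class $[\vartheta\wedge\omega]$ is a combination of contracted surfaces, so Lemma \ref{van} gives $\gamma\cdot\alpha=\gamma^2>0$. By the same lemma, $\alpha$ is not in the span of contracted surfaces. Finally, Theorem \ref{thweak}(b) shows that $\alpha$ is not pseudo-effective.
\end{proof}

\begin{rema}
The application to the generalized Hodge conjecture in \cite[\S6]{djv} uses Conjecture \ref{conj2} only for one particular class on $X\times X$. Our example does not rule out that special case.
\end{rema}

\end{document}
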